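# Free-by-cyclic groups are linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping torus of every automorphism of a finitely generated free group is linear over ℂ. The faithful representation can be chosen so that any prescribed finite set of elements has only roots of unity as eigenvalues.

## 1. Introduction

The mapping torus of an injective endomorphism of a finitely generated linear group is residually finite [BS], but it need not be linear. Wehrfritz [We] and Druţu–Sapir [DS] gave counterexamples with free base, and Lee [Le] gave solvable, residually 2 counterexamples. All of these use non-surjective endomorphisms. We settle the case of automorphisms of free groups, that is, of the groups Fₙ ⋊ ℤ.

The best previous results are the following.

- Hyperbolic free-by-cyclic groups are virtually special, hence linear (Hagen–Wise [HaW] and Agol [Ag]).
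- Mapping tori of homeomorphisms of surfaces with boundary are linear, by work of Wise, Liu and Przytycki–Wise. Wu–Ye, and independently Wise, recently proved that all 3-manifold groups are linear; see [WY].
- Gersten's group F₃ ⋊ ℤ is not virtually special, and is not linear in positive characteristic [Bu]. Wise [W2] recently proved that it is linear over ℝ, as are all residually finite tubular groups.

To my knowledge the general case was open, even for polynomially growing automorphisms.

Call a matrix *quasi-unipotent* if some positive power of it is unipotent.

**Theorem 1.1.** *Let G = Fₙ ⋊ ℤ and let S ⊂ G be finite. There is a faithful representation G → GL_N(ℂ) in which every element of S is quasi-unipotent.*

Every finitely generated free-by-cyclic group, with free kernel of any rank, embeds in some Fₙ ⋊ ℤ [Li].

**Corollary 1.2.** *Every finitely generated virtually free-by-cyclic group is linear over ℂ.*

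The examples above show that neither surjectivity nor characteristic zero can be dropped. The proof gives no bound on N, and it does not give linearity over ℤ.

We induct on n, following the scheme of Dahmani–Krishna–Mutanguha [DKM]. Control of the set S is what makes the induction work. There are three new tools:

- bending along a tree while keeping S quasi-unipotent (§3);
- extension of representations across cyclic splittings (§4);
- extension of homomorphisms from peripheral subgroups (§5).

The leading-coefficient method goes back to Shalen [Sh]. Matrix entries that detect edge groups are used in [DT], [W2] and [WY]. Proposition 5.2 adapts the hyperplane words of Haglund–Wise [HW].

## 2. The inductive hypothesis

### Admissible representations

Representations are complex and finite-dimensional. For a finite set S ⊂ G, a representation is *S-admissible* if every element of S is quasi-unipotent in it. This is preserved by sums, tensor products, duals, complex conjugates and subquotients.

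If H ≤ G has finite index, there is a finite S′ ⊂ H such that S′-admissible representations induce S-admissible ones. It consists of suitable powers of conjugates of elements of S. We replace S by S′ tacitly when passing to H.

Let 𝒰 be the class of finitely generated groups that have a faithful S-admissible representation for every finite S. It contains ℤ. It is closed under finitely generated subgroups, finite products and finite-index overgroups.

A subgroup H ≤ A is *detectable* if, for every finite S, some S-admissible representation has an H-invariant vector x and an H-invariant covector φ with

H = {g ∈ A : φ(gx) = 0}.

It suffices to find, for each S, a family of H-bi-invariant functions with common zero set H that are polynomial in the entries of one S-admissible representation. Indeed, finitely many of them, fᵢ, suffice by Hilbert's basis theorem. Take x = Σ|fᵢ|² in the span of its right translates, and let φ be evaluation at 1.

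Characters determine semisimplifications. Hence:

**(2.1)** If x′ and y′ commute and tr w(x,y) = tr w(x′,y′) for all words w, then ⟨x,y⟩ is solvable.

### Systems

For a group Q, a *Q-system* on G is a finite right G-set Ω with a map θ: Ω × G → Q satisfying θ(ω,gh) = θ(ω,g)θ(ωg,h). Up to coboundaries, this is a finite list of homomorphisms from finite-index subgroups of G to Q. So systems can be induced from finite-index subgroups. An *m-fold cover* of a system is its pullback along an m-to-one map of G-sets.

The *holonomy* of g at ω is θ(ω,gⁿ), where n is the length of the ⟨g⟩-orbit of ω. Call ω *live* for g if this holonomy has infinite order, and *dead* otherwise. The *count* a_θ(g) is the number of live points. It is additive under disjoint unions. It is unchanged when g is replaced by a conjugate or a nonzero power.

If Q ≤ GL_N(ℂ), a system gives a representation on (ℂᴺ)^Ω. Call the system admissible if this representation is.

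### Flexible groups

A *fibred group* is a group G with unique roots, together with a nonzero homomorphism χ: G → ℤ whose kernel F is free of finite rank. Subgroups carry the restriction of χ.

If an automorphism acts trivially on H₁(Fₙ;ℤ/6), its mapping torus is residually 2 and residually 3, and so has unique roots. Thus every Fₙ ⋊ ℤ is virtually fibred, with the same kernel.

Call t₁,…,t_k ∈ G *independent* if χ(tᵢ) > 0 for all i and no two have conjugate nontrivial powers. Given such elements and a finite set S, define 𝒞 ⊂ ℚᵏ as follows. A vector d lies in 𝒞 if some S-admissible SL₂(ℂ)-system θ satisfies

a_θ(tᵢ) = m dᵢ + c for all i, with m > 0 and c rational.

This is a convex cone. We say G *has free counts* if 𝒞 = ℚᵏ for all such data. We say G is *flexible* if G ∈ 𝒰 and all its finite-index subgroups have free counts.

A prescription of counts for G can be solved in a normal finite-index subgroup: give the value dᵢ to all conjugates of powers of tᵢ, and induce. Hence a fibred group with a flexible finite-index subgroup is flexible. We shall prove that **every fibred group is flexible**.

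Let U ∈ SL₂(ℂ) be the standard unipotent matrix. Adding the one-point system U^χ raises all counts by one.

For an additive ℚ-system α, the *slope* of t at ω is α(ω,tⁿ)/χ(tⁿ), where n is the orbit length. The systems U^α and U^(χ−α) are admissible for every S. Their dead points are the points of slope 0 and slope 1, respectively. Write **e**ᵢ for the standard basis of ℚᵏ.

**Lemma 2.1.** *Let I and I′ be disjoint sets of indices, and let mᵢ (i ∈ I) be distinct nonzero rationals. Suppose that for all rationals with w₁+w₂+w₃ = 0 there are a ℚ-system α and a function w: Ω → {0,w₁,w₂,w₃} attaining w₁, such that tᵢ has slope mᵢw(ω) for i ∈ I and slope 0 for i ∈ I′.*

*Then, for each i ∈ I, the cone 𝒞 contains vectors agreeing with* ±**e**ᵢ *on I ∪ I′. If I = {i}, it suffices to have one α with zero slopes on I′ and some nonzero slope for tᵢ.*

*Proof.* With w₁ = 1/mᵢ and w₂ generic, U^(χ−α) gives −**e**ᵢ. The system U^α gives the sum of the **e**ⱼ over j ∈ I. For the last statement, rescale α so that some slope equals 1. ∎

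We obtain such systems α from systems with values in ℚ³ ⋊ Sym(3), by taking coordinates on Ω × {1,2,3}. Holonomy of finite order then gives slope 0.

**Lemma 2.2.** *Let A be flexible, and let t, t′, t₁,…,t_k ∈ S have χ > 0.*

(a) *Every S-admissible SL₂-system is contained in one whose counts on the tᵢ are equal. Every S-admissible representation is a summand of one into some SL_N in which the unipotent parts of the tᵢ are conjugate and nontrivial.*

(b) *If ⟨t⟩ ∩ ⟨t′⟩ = 1, some S-admissible SL₂-system has a point that is live for t and dead for t′.*

(c) *⟨t⟩ is detectable in A.*

*Proof.* (a) We may assume the tᵢ are independent. For systems, take several copies and add a system that cancels the differences of the counts.

For representations, note that composing θ with Symⁿ⁻¹ contributes a_θ(tᵢ) Jordan blocks of size n to the unipotent part of tᵢ, and otherwise only trivial blocks. So we can equalise the numbers of blocks of each size n ≥ 2 in the same way. Finally add U^χ and the inverse of the determinant.

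(b) Take powers so that χ(t) = χ(t′). Let H be the kernel of a finite quotient in which t ≠ t′. By uniqueness of roots, no nontrivial powers of t and t′ are conjugate in H. So H has an admissible system with more live points for a power of t than for a power of t′. Induce it to A.

(c) Functions on a finite-index subgroup extend by zero to coefficients of induced representations. We may therefore pass to χ⁻¹(χ(t)ℤ) and rescale so that χ(t) = 1.

Let ρ be faithful and S-admissible, and let E be the algebra of matrices commuting with ρ(t). Put g₀ = g t^(−χ(g)) ∈ F. Multiplying g on either side by t changes g₀ at most by conjugation by t. So the equations

tr w(ρ(t),ρ(g₀)) = tr w(ρ(t),1) for all words w,

tr(z(ρ(g₀)−1)) = 0 for all z ∈ E

are given by bi-invariant functions of g. They are polynomial in the entries of ρ, ρ(t)^χ and their duals. We show that, for suitable ρ, they force g₀ = 1.

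By (2.1), the first family makes ⟨t,g₀⟩ solvable. Its intersection with F is then cyclic, so t² commutes with g₀. By uniqueness of roots, g₀ lies in the centraliser F_t of t in F.

The second family now says that ρ(g₀)−1 lies in the radical of the trace form on E, which is a nilpotent ideal. Such elements g₀ form a nilpotent normal subgroup of the free group F_t. This subgroup is trivial unless F_t = ⟨a⟩ is infinite cyclic.

In that case apply (b) to at and t, and add the resulting representation to ρ. Then ρ restricted to ⟨a,t⟩ has a summand on which t is scalar and a has infinite order. The second family excludes every aʲ ≠ 1. ∎

## 3. Bending along a tree

Actions on trees are without inversions and have finite quotient. The *S-axes* are the axes of the conjugates of the loxodromic elements of S.

**Lemma 3.1.** *Suppose edge stabilisers are separable. After passing to a normal finite-index subgroup, every S-axis covers an embedded circle in the quotient graph. This persists in further finite-index subgroups.*

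*Proof.* There are finitely many orbits of pairs of adjacent edges on S-axes. Separability lets us give the two edges of each pair distinct images, so that the axes immerse. By M. Hall's theorem, all elevations of these finitely many immersed cycles embed in some finite regular cover. ∎

**Theorem 3.2.** *Let a countable group G act on a tree T with separable edge stabilisers, and let S ⊂ G be finite. Suppose that for every edge e and endpoint v, some S-admissible representation of G has a G_e-invariant vector x and a G_e-invariant covector φ with*

*G_e = {g ∈ G_v : φ(gx) = 0}.*

*Then G has an S-admissible representation whose kernel acts trivially on T.*

*Proof.* By induction of representations, we may assume the conclusion of Lemma 3.1. Orient the edges invariantly, with initial and terminal vertices e⁻ and e⁺.

A *pairing* on a G-set is a function k(x,y) = φ_x(v_y), where y ↦ v_y and x ↦ φ_x are equivariant maps to an S-admissible representation and its dual. Pairings form an algebra closed under complex conjugation.

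Summing squared absolute values in the hypothesis gives a pairing k₀ ≥ 0 on edges. It vanishes on the diagonal. It is positive on two distinct edges in one orbit that have the same initial vertex or the same terminal vertex.

We use the following *bending* construction. Let (ρ,W) be a representation, and let e ↦ M_e ∈ GL(W) be equivariant. For vertices x and y, put

M(x,y) = ∏ M_e^(ε_e),

taken in order along the geodesic from x to y. Here ε_e = ±1 is the direction in which e is crossed.

Fix a vertex o. Then ρ′(g) = M(o,go)ρ(g) is a representation, and ρ′(g) is conjugate to M(x,gx)ρ(g) for every vertex x. If ρ′ is admissible, and w and ψ are a ρ-invariant vector and covector, then ψ(M(x,y)w) is a pairing on vertices.

List the edge orbits as E₁,…,E_m. Let Tᵢ consist of all vertices and the edges in E₁ ∪ … ∪ Eᵢ. We construct pairings dᵢ ≥ 0 on vertices that vanish on the diagonal and are positive on distinct vertices in one component of Tᵢ. The map y ↦ v_y underlying d_m is then injective, which proves the theorem.

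Put d₀ = 0. Assume dᵢ₋₁ is given, and write E = Eᵢ. A *reversal* is a pair of consecutive E-edges on a geodesic in Tᵢ that are crossed in opposite directions.

**Step 1: a pairing that vanishes along axes.** On E put

k₁(e,f) = k₀(e,f) + dᵢ₋₁(e⁻,f⁻) + dᵢ₋₁(e⁺,f⁺).

This is positive on reversals. Let h(x,y) be the signed number of E-edges from x to y, and put a(e,f) = h(e⁻,f⁻). Then h and a are pairings, and so is the indicator function of the condition n | a. Also a = 0 on reversals.

The E-edges on an S-axis all point the same way. Index them so that a(e_j,e_l) = l−j. By admissibility there is an n such that l ↦ k₁(e_j,e_{j+l}) agrees on nℤ with a real polynomial p, with p(0) = 0. One n works for all S-axes, and only finitely many polynomials p occur. Put

k₂ = 1_{n|a} · k₁ · ∏_p (k₁ − p(a))².

Then k₂ ≥ 0, and k₂ is positive on reversals. It vanishes on the diagonal and on all pairs of edges on a common S-axis.

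**Step 2: increasing the range.** Write k₂(e,f) = φ_e(v_f) in a representation V. On ℂw₀ ⊕ V ⊕ ℂw₁, with w₀ and w₁ invariant, define

N_e w₁ = v_e, N_e v = φ_e(v)w₀ for v ∈ V, N_e w₀ = 0.

Then N_e² = 0. Bending by 1+N_e gives a block triangular, hence admissible, representation. So

q(x,y) = Σ_{e<f} ε_e ε_f k₂(e,f)

is a pairing, where the sum is over E-edges in order along [x,y]. Let k₃(e,f) be the sum of q(x,y)² over the endpoints x of e and y of f. It too vanishes on the diagonal and on pairs on a common S-axis.

Fix a directed geodesic in Tᵢ. Call a subsegment *null* if k₂(e,f) = 0 for all its E-edges e < f. A null segment has no reversal, so its E-edges all have the same sign.

Suppose [e,f] is not null but is a concatenation of two null segments. Then its sum q has a nonzero term, and all its nonzero terms have the same sign. Thus k₃(e,f) > 0. We deduce:

**(∗)** If [e,f] is not null, there are E-edges e = g₀ < … < g_l = f with l ≥ 1 and every k₃(g_j,g_{j+1}) > 0.

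Indeed, let g be the first edge for which [e,g] is not null. If [g,f] is null, then k₃(e,f) > 0. Otherwise k₃(e,g) > 0, and we induct on [g,f].

**Step 3: a positive leading coefficient.** Write k₃(e,f) = ψ_e(y_f) in a representation V′. After adding two trivial summands, we may assume there are an invariant vector y₀ and an invariant covector ψ₀ with ψ_e(y₀) = ψ₀(y_e) = 1 and ψ₀(y₀) = 0.

On V′ ⊕ ℂw, with w invariant, define N_e w = y_e and N_e v = ψ_e(v)w for v ∈ V′. Then N_e³ = 0. Bend by M_e = exp(sN_e), where s ∈ ℂ is transcendental over the field generated by the values of k₃.

The result is admissible. This is clear for elliptic elements of S. For a loxodromic u ∈ S, let V₀ be the span of the y_e with e on its axis. The flag

0 ⊂ V₀ ⊂ V₀ ⊕ ℂw ⊂ V′ ⊕ ℂw

is u-invariant, and each N_e with e on the axis lowers it strictly. So bending does not change the eigenvalues of u.

Expand the pairing Δ(x,y) = ψ₀(M(x,y)y₀). It is a sum over sequences of E-edges

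e₁ ≤ f₁ < e₂ ≤ f₂ < … < e_r ≤ f_r, r ≥ 1,

on [x,y]. The corresponding term is

s²ʳ ∏_j c(e_j,f_j) ∏_{j<r} k₃(f_j,e_{j+1}),

where c(e,e) = 1/2 and c(e,f) = ε_e ε_f for e < f.

Suppose [x,y] ⊂ Tᵢ contains an E-edge. Take a nonzero term with r maximal. If some c(e_j,f_j) were negative, then [e_j,f_j] would not be null. Using (∗), we could replace the pair (e_j,f_j) by (g₀,g₀),…,(g_l,g_l) and get a nonzero term with larger r.

So all terms of top degree have positive coefficients, and Δ(x,y) ≠ 0. Put dᵢ = dᵢ₋₁ + |Δ|². ∎

Graph products preserve linearity over ℂ [BN]. We need a refinement.

**Corollary 3.3.** *A graph product of finitely many groups in 𝒰 lies in 𝒰.*

*Proof.* Induct on the number of colours in a proper colouring of the graph. Removing one colour class leaves a graph product A ∈ 𝒰. The whole group is a star of groups with centre A, leaves L_v × Q_v and edge groups L_v. Here the Q_v are the removed vertex groups and the L_v are their link subgroups.

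The group is residually finite [Gr], and it retracts onto A, Q_v and L_v. In particular each L_v is separable. The retraction to Q_v gives the hypothesis of Theorem 3.2 at a leaf.

At the centre it suffices to show that L = L_v is detectable in A. Let z have order 3. The group A ∗_L (L × ⟨z⟩) has the index-three subgroup A ∗_L A ∗_L A. This is a graph product with the same colours as A, so both groups lie in 𝒰.

In a faithful admissible representation, consider the L-bi-invariant functions

g ↦ tr w(z,gzg⁻¹) − tr w(z,z).

They vanish on L. For g ∈ A∖L, the group ⟨z,gzg⁻¹⟩ ≅ ℤ/3 ∗ ℤ/3 is not solvable. By (2.1), their common zero set in A is L.

The representation given by Theorem 3.2 has kernel inside A. Add one that is faithful on the retract A. ∎

## 4. Cyclic splittings

We begin with a lemma about free products.

**Lemma 4.1.** *Let H act on a tree with trivial edge stabilisers and finitely generated ℂ-linear vertex stabilisers. Let S be a finite set of loxodromic elements, and let Q be a group generated by elements of finite order.*

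(a) *Given a vertex p and σ: H_p → Q, there are a finite-index subgroup H′ and r: H′ → Q with the following properties. It equals σ on H′ ∩ H_p. It is trivial on stabilisers of vertices outside H′p. It has finite image on the stabiliser of each S-axis.*

(b) *Suppose H acts freely. Given an oriented S-axis ℓ and q ∈ Q, there are a finite-index subgroup H′ and r: H′ → Q sending the positive generator of the stabiliser of ℓ to q, with finite image on the stabiliser of each S-axis outside H′ℓ.*

*Proof.* Each edge lies on finitely many S-axes, and distinct S-axes overlap in fewer than L edges, for some L. Pass to a torsion-free normal finite-index subgroup, with quotient graph Λ. By residual finiteness we can arrange that, for each edge, the union of the length-L segments of S-axes containing it embeds in Λ. The orbits of S-axes then give distinct primitive immersed cycles in Λ.

Lift these cycles to lines in the universal cover of Λ, and mark a lift p̃ of p. Each of the finitely many lines ℓ through p̃ turns there by an element b_ℓ of the vertex group. Write σ(b_ℓ)⁻¹ as a product of elements of finite order. Label edges of ℓ, in order after p̃, by these factors, and mark those edges.

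The family of lines is locally finite and has bounded overlaps. So we can choose the marked edges successively in such a way that a line through p̃ contains only its own marked edges, and every other line contains at most one.

Let y be a marked vertex or edge, and let ℓ be one of the finitely many lines meeting a marked cell. The set {δ ∈ π₁Λ : δy ⊂ ℓ} is a finite union of cosets of the cyclic group Stab(ℓ). By M. Hall's theorem, choose a normal finite-index subgroup that avoids all these cosets other than Stab(ℓ) itself. Choose it also so that the convex hull of the marked cells embeds in the corresponding cover.

In that cover, define r by σ at the marked vertex, by the labels on the marked edges, and trivially elsewhere. A cycle through the marked vertex has trivial image. Any other cycle crosses at most one label, once. This proves (a).

For (b), label only the given line, by factors with product q. ∎

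A fibred group G is of **type I** if it acts on a tree T with flexible vertex stabilisers, and with edge stabilisers that are maximal cyclic subgroups on which χ ≠ 0. This passes to finite-index subgroups.

**Proposition 4.2.** *Groups of type I are flexible.*

### Preparation

Fix S, and include in it the elements whose counts are to be prescribed.

The kernel F acts freely on edges. An edge stabiliser ⟨t⟩ is separable, since it is the intersection of the groups F′⟨t⟩ with F′ characteristic of finite index in F. By uniqueness of roots, two edge stabilisers are equal or intersect trivially.

If the axes of two elements overlap in more than the sum of their translation lengths, their commutator fixes an edge and so is trivial. Hence distinct S-axes overlap in fewer than L edges, for some L ≥ 2. Similarly, the stabiliser of an axis is virtually abelian. By uniqueness of roots it is abelian, so it acts by translations.

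Call an axis *flat* if all its edges have the same stabiliser. Each edge lies on finitely many flat S-axes. Pass to a normal finite-index subgroup satisfying Lemma 3.1, with quotient graph Λ. By separability, arrange also that, for each edge, the union of the length-L segments of flat S-axes containing it has no two edges identified in Λ.

An element that carries an edge of a flat axis to the next edge with the same image must then preserve the axis. The stabiliser of the axis is generated by this element and the edge stabiliser. So, for the purpose of admissibility, we may assume that each flat loxodromic in S goes exactly once around its circle.

Write the edge relations as t_e e = e t_ē, where t_e lies in the initial vertex group of e and χ(t_e) > 0. Choose the edge inclusions so that generators t_e which are conjugate in a vertex group are equal. Put all t_e in S, and conjugate the elliptic elements of S into the vertex groups.

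Write the loxodromic elements of S as cyclically reduced words e₁b₁⋯e_l b_l. For a flat one, the two edge generators adjacent to each b_j are equal and commute with b_j. Call these elements b_j the *flat turns*.

### Gluing systems

**Lemma 4.3.** *Let κ: SL₂(ℂ) → Q = SL_N(ℂ) be a nontrivial algebraic representation, and put J = κ(U). For each vertex v of Λ, let θ_v be a Q-system on G_v that is admissible for S ∩ G_v. Assume the following.*

- *The counts of t_e and t_ē agree for every edge e.*
- *Every θ_v is the image under κ of an SL₂-system, with at most one exception θ_p.*
- *The exception is a one-point system ρ in which the flat turns are quasi-unipotent and each ρ(t_e) has unipotent part conjugate to J.*

*Then there is an S-admissible Q-system on G whose restriction to each G_v is the union of an m-fold cover of θ_v ⊔ κτ_v and a system with trivial cocycle. Here m is independent of v. The τ_v are SL₂-systems whose counts take one common value on any prescribed finite set of vertex-group elements with χ > 0.*

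*Proof.* **Traps.** Each non-flat loxodromic u ∈ S has a turn e b f with ⟨t_ē⟩ ≠ b⟨t_f⟩b⁻¹. Lemma 2.2(b) gives a system on the vertex group with a point ω that is live for t_ē, such that ωb is dead for t_f. Call ω the *trap* for u.

Use Lemma 2.2(a) and copies of U^χ to enlarge these systems to admissible systems τ_v. We can make their counts take one common value on all t_e and all the prescribed elements. Add κτ_v to θ_v.

**Gluing.** Multiply each underlying set Ω_v by ℤ/n, on which G_v acts through χ. For n sufficiently divisible, all ⟨t_e⟩-orbits have length n/χ(t_e), and their holonomy is 1 or conjugate to J. Add copies of ℤ/n with trivial cocycle until all Ω_v have the same size.

All nonzero powers of J are conjugate to J. So there are *frames* c_e(ω) ∈ Q with

θ(ω,t_e) = c_e(ω) J c_e(ωt_e)⁻¹

at live points, and with 1 in place of J at dead points. At points coming from SL₂-systems, choose the frames in κ(SL₂). At points coming from ρ, write ρ(t_e) = cJsc⁻¹, where s has finite order and commutes with J, and c depends only on the element t_e. Choose those frames of the form csʲ.

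For each edge, choose an equivariant bijection ω ↦ ωe between the sets at its ends that preserves liveness. Put θ(ω,e) = c_e(ω)c_ē(ωe)⁻¹. The edge relations hold, so this defines a system on G, and hence a finite cover of the graph of groups. The edges of this cover are live or dead.

**Flat cycles.** A lift of a flat cycle is everywhere live or everywhere dead. In the live case, its holonomy is conjugate to a product of factors

c_ē(ω)⁻¹ θ(ω,b) c_f(ωb),

and each factor commutes with J.

A factor coming from SL₂ has the form κ(±Uˣ). It is central of finite order in the reductive quotient of the centraliser of J.

The other factors lie in ⟨s, c⁻¹ρ(b)c⟩ for one fixed flat turn b, because the cycle passes through p at most once in Λ. This group is abelian and consists of quasi-unipotent matrices.

Hence the holonomy is quasi-unipotent, whichever bijections were chosen. The same argument applies if we first pull all the data back to a finite cover of Λ.

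**Non-flat cycles.** Choose a class in H¹(Λ;ℤ) that is nonzero on the circles of S. Pull the data back to the corresponding cyclic cover of large prime degree. Each non-flat u has one elevation, and it is very long. We can therefore choose pairwise disjoint embedded arcs on these elevations, each containing |Ω_v| occurrences of its trap turn.

Choose the bijections successively along each arc. Follow the lifts of the arc that have been live so far. At each trap turn, send one of them to the trap. At the end of the arc none remains. Choose the remaining bijections arbitrarily. Now every closed lift of a non-flat cycle crosses a dead edge.

**Correction.** In the resulting cover, collapse each component of the subgraph of live edges to a vertex. Replace its fundamental group by its image in Q, and kill the dead edge groups. Each component of the cover becomes a graph of linear groups with trivial edge groups.

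A lift of a loxodromic element of S that crosses a dead edge remains loxodromic, since it crosses that edge in only one direction. All other lifts of elements of S have quasi-unipotent images in vertex groups.

The group Q is generated by elements of finite order. Apply Lemma 4.1(a) at each new vertex, with σ the inclusion into Q, and induce to G. Each resulting system is S-admissible. On the vertex groups it is a finite cover of the chosen live component, and is trivial elsewhere. Take the disjoint union of these systems, with multiplicities that equalise the covering degrees. ∎

### Proof of Proposition 4.2

**Membership in 𝒰.** Let ρ₀ be a representation of a vertex group G_p that is admissible for S ∩ G_p and the flat turns. Enlarge it by Lemma 2.2(a) to a representation ρ as in Lemma 4.3. Use the one-point systems J^χ at all other vertices.

Lemma 4.3 gives an S-admissible representation of G. Its restriction to G_p contains ρ ⊗ ℂ[G_p/B] as a summand, for some finite-index subgroup B. So it contains ρ₀ as a summand.

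Lemma 2.2(c) now gives the hypothesis of Theorem 3.2. To the representation from that theorem, add one that is faithful on a vertex group. The sum is faithful.

**Elliptic counts.** Prescribe values dᵢ on the elliptic tᵢ. Extend the prescription to the edge generators, consistently with conjugacy of powers in G. Realise these values in each vertex group. By taking copies and adding U^χ, make the constants m and c the same at all vertices. Lemma 4.3, with κ the identity, shows that 𝒞 maps onto the elliptic coordinates.

**Loxodromic counts.** We first arrange that oriented axes of conjugates of the tᵢ that lie in different G-orbits have different images in a finite quotient graph.

Let Ĝ be the semidirect product of G with the free group on symbols z_e, one for each edge of T. The kernel of χ on Ĝ is the free product of F and a free group of finite rank. So Ĝ is free-by-cyclic, and is therefore conjugacy separable [DHKT, Theorem A].

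To a segment of length L with first edge e and last edge f, associate z_e z_f². Two such elements are conjugate in Ĝ exactly when the segments lie in one G-orbit. Separate the finitely many conjugacy classes that arise from our axes in a finite quotient of Ĝ. Let G′ be a finite-index subgroup of G that lies in the kernel and satisfies Lemma 3.1. Then G′\T is the required graph. In particular, an axis is distinguished from its reverse.

Fix an oriented axis ℓ. After conjugating, let tᵢ (i ∈ I) be the listed elements with axis ℓ, with no other listed element having its axis in Gℓ. Let mᵢ be the signed translation length of tᵢ divided by χ(tᵢ). The mᵢ are nonzero. They are distinct, because F acts freely on edges and the tᵢ are independent.

Apply Lemma 4.1(b) to π₁(G′\T), with q = (w₁,w₂,w₃). This element lies in the subgroup of ℚ³ ⋊ Sym(3) generated by involutions. After rescaling, we obtain the hypothesis of Lemma 2.1, with I′ consisting of all other indices. So ±**e**ᵢ ∈ 𝒞 for every loxodromic tᵢ, and 𝒞 = ℚᵏ. ∎

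## 5. Relatively geometric actions

Let G be torsion-free and hyperbolic relative to finitely many proper, infinite, residually finite subgroups. An action on a CAT(0) cube complex X is *relatively geometric* if it is cocompact, peripheral subgroups are elliptic, and every nontrivial cell stabiliser has finite index in a maximal parabolic subgroup.

Subdivide so that stabilisers fix their cells pointwise. For a maximal parabolic subgroup P, let X_P be the union of the cells whose stabiliser is a nontrivial subgroup of P. It is the fixed set of a finite-index subgroup of P. The X_P are pairwise disjoint finite convex subcomplexes.

We consider two more types of fibred group. Both pass to finite-index subgroups.

**Type II.** G is hyperbolic relative to a finite, possibly empty, family of proper flexible subgroups, and acts relatively geometrically on a CAT(0) cube complex. It has a classifying space obtained from those of the peripheral subgroups by adding cells of dimension at most 2.

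**Type III.** G is the fundamental group of a finite bipartite graph of groups with the following properties.

- Vertex groups of the first kind are flexible.
- Vertex groups of the second kind, of which there is at least one, are fundamental groups of finite-volume hyperbolic 3-manifolds with torus cusps.
- The edge groups at a manifold vertex are the groups of distinct cusps. At least one cusp of each manifold is unused; call such cusps *free*.
- Each manifold group acts relatively geometrically on a CAT(0) cube complex, with every cusp group A fixing X_A pointwise.

A group of type III is hyperbolic relative to its vertex groups of the first kind and its free cusp groups [Da]. It also acts relatively geometrically. For a vertex group P of the first kind, let X_P be a wedge of the X_A over the incident edges, with trivial P-action. Glue the cube complexes of the manifold groups to copies of these along the convex sets X_A, following the Bass–Serre tree.

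### Fillings

A *filling* is a conjugation-equivariant choice of finite-index normal subgroups N_P ≤ P that act trivially on X_P. Put

K = ⟨all N_P⟩, Γ = G/K, Y = K\X.

For sufficiently deep fillings, K ∩ P = N_P and Γ is hyperbolic [Os]. Moreover Y is a CAT(0) cube complex on which Γ acts properly and cocompactly ([GM]; [EG, Proposition 2.3]). Each X_P maps by a local isometry, hence isomorphically, onto a convex subcomplex Z_P of Y.

By [Ag], Γ is virtually special. We use three consequences.

- **(F1)** Quasiconvex subgroups of Γ, and their double cosets, are separable [HW, Mi].
- **(F2)** Given a finite subcomplex and a finite set of hyperplanes of Y, there is a torsion-free normal finite-index Γ₁ ≤ Γ as follows. The subcomplex embeds in Γ₁\Y, and the hyperplanes have distinct embedded images that cross only if the hyperplanes do. This follows from (F1).
- **(F3)** Every class in H²(Γ₁;𝔽₂) vanishes on a finite-index subgroup. This is cohomological goodness [MZ].

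A *pair at P* consists of hyperplanes H, H′ of X dual to two edges at a vertex of X_P. The edges must not lie in X_P, and they must be equal or span a square. There are finitely many orbits of pairs. The image Θ of H ∪ H′ in Y is disjoint from Z_P. Its closure in Ȳ = Y ∪ ∂Y is star-shaped, hence contractible.

### Extending peripheral homomorphisms

**Proposition 5.1.** *Let G be of type II or III, and let H, H′ be a pair at P. Let σ be a homomorphism from a finite-index subgroup of P to a group Q, whose values are products of involutions. Assume one of the following:*

1. *G is of type II;*
2. *σ factors through ℤ;*
3. *G is of type III and P is not a free cusp group.*

*Then there are a finite-index subgroup G₂ ≤ G and r: G₂ → Q such that r = σ on G₂ ∩ P and r is trivial on the stabilisers of H and H′.*

*On every other maximal parabolic subgroup P′, either r is trivial, or P′ = gPg⁻¹ and r is conjugate there to x ↦ σ(g⁻¹xg). In case 3, free cusp groups are exempt from this last statement.*

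*Proof.* Take a deep filling with N_P in the domain of σ. Bundles are principal bundles with discrete structure group. Over a punctured neighbourhood of Z_P, the map X → Y gives an N_P-bundle. Call the associated Q-bundle the *σ-bundle*.

**Step 1.** We construct a finite union Z of sets Z_{P′}, disjoint from Θ, and a Q-bundle 𝓛 on Ȳ∖Z. They will have these properties.

- Z consists of Z_P and, in case 3 only, some sets belonging to free cusps.
- Near Z_P, the bundle 𝓛 is the σ-bundle. Near any other Z_{P′} ⊂ Z, it is associated with a homomorphism N_{P′} → Q.
- On a neighbourhood O of ∂Y ∪ Θ, it is pulled back by a map f: O → R, where R is a finite graph whose edge holonomies are products of involutions.

In cases 1 and 2, put Z = Z_P. Retract Ȳ∖Z into a small punctured neighbourhood of Z, along geodesics towards a fixed point of Z. Pull back the σ-bundle. In case 2 this bundle is pulled back from a circle, as required.

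*Case 1.* The complexes X and X_{P′} are contractible, and G acts freely outside the X_{P′}. Let 𝒫 be the peripheral structure. For k ≥ 3 we get

Hᵏ_c(Y) = Hᵏ_c(Y, ⋃Z_{P′}) = Hᵏ(G,𝒫; ℤΓ) = 0.

By Bestvina–Mess [BM], dim ∂Y + 1 is the largest k with Hᵏ_c(Y) ≠ 0. So dim ∂Y ≤ 1.

Cover ∂Y ∪ Θ by finitely many open sets on which the underlying N_P-bundle is trivial. Let one of them contain the closure of Θ, and let the others avoid it. Since dim ∂Y ≤ 1, this cover can be shrunk to closed sets, still covering a neighbourhood O, with no triple intersections.

The transition functions take finitely many values on the compact double intersections. Let R have one vertex for each set and one edge for each value of each transition function. A partition of unity gives f.

*Case 3.* For each used cusp, choose a geodesic in the corresponding ℍ³ from that cusp point to a free cusp point. Call the G-translates of these geodesics *arcs*. Choose invariant horoballs so small that an arc meets only the horoballs at its ends.

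Replace each horoball by the cone on its horosphere. Identify the apexes that belong to the same vertex of the first kind. This gives a simply connected G-space X′ with apexes v_{P′}.

There is a G-map Φ: X → X′ that is conical near each X_{P′} and satisfies Φ⁻¹(v_{P′}) = X_{P′}. To construct it, map the frontiers of regular neighbourhoods of the X_{P′} to the horospheres, map their complements to the truncated copies of ℍ³, and cone. This is possible because these targets are contractible and the action on the corresponding domains is free.

For a deep filling, Y′ = K\X′ is CAT(0). Indeed, it is simply connected because K is generated by point stabilisers. Also, coning off cusp tori of systole greater than 2π gives a locally CAT(0) metric. This metric is unchanged outside the cusps, and radial lines in the cones are geodesic [FM]. So arcs map to geodesics in Y′. The induced map Y → Y′ is a quasi-isometry and extends to the compactifications.

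The link of the image of v_P is a finite union of tori. We claim that, for a deep filling, each torus has an arc through it that misses the image of Θ.

The set Φ(H) meets only finitely many Stab(H)-orbits of arcs. This holds because H is cocompact, and Stab(H) virtually contains every P′ for which H meets X_{P′}. The number of these orbits does not depend on the filling.

Suppose two arcs from v_P have K-translates in the same such orbit. Then some p ∈ P ∩ K·Stab(H) carries one to the other. In Y, the element p fixes Z_P pointwise and preserves the image of H. So it fixes the image of the edge defining H. That edge has trivial stabiliser in G, so p ∈ K, and the two arcs have the same image.

The same argument applies to H′. So only boundedly many images of arcs from v_P meet the image of Θ. But the torus of a cusp group A carries at least [A : A ∩ N_P] of them. This proves the claim.

Let Ξ be the union of one such arc for each torus. It is a convex tree. A punctured regular neighbourhood of Ξ is homotopy equivalent to a disjoint union of genus two surfaces. Each is the connected sum of a torus at v_P and the torus at the free cusp where its arc ends.

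Retract the complement of Ξ in the compactification into this neighbourhood. Then fold each surface onto its punctured torus at v_P, and pull back the σ-bundle. The resulting bundle comes from a graph, since punctured tori are homotopy equivalent to graphs.

A meridian of an arc maps to a commutator in an abelian cusp group, so it has trivial holonomy. The bundle therefore extends over the interiors of the arcs. Its pullback to Ȳ is the required 𝓛. This completes Step 1.

**Step 2: separating the involutions.** The closure of Θ is contractible. By homotopy extension, we may assume that f maps it to a vertex of R. Factor the edge holonomies into involutions ι_j, placed at marked points m_j in the interiors of edges. Choose δ so that the marked points and vertices are pairwise more than 20δ apart.

Let Z′ be a finite convex subcomplex containing a very large ball around Z. Let W be the union of the cubes meeting Z′; it is convex. Let ∂W consist of the cubes of W that are disjoint from Z′.

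For a vertex w of ∂W, let S(w) be the set of hyperplanes separating w from Z′. Let ℋ be the union of these finite sets. Any cube of ∂W containing w lies in the carrier of every member of S(w).

Since Y is hyperbolic, convex sets far from a base point have small diameter in Ȳ. So we may assume that f maps the carrier of each member of ℋ to a set of diameter less than δ.

Let ℋ_j consist of those members whose carriers have an image meeting the 3δ-ball about m_j. Carriers belonging to different ℋ_j are disjoint from each other and from Θ. Call an edge a *j-edge* if it is dual to a member of ℋ_j.

Order ℋ. For each member, choose an unmarked point of R within δ of the image of its carrier. Send each vertex w of ∂W to the point chosen for min S(w). Short paths between these points represent 𝓛|∂W by a cocycle ℓ on edges. Its values are 1 and the ι_j, and ι_j occurs only on j-edges. Write ℓ = ∏ ι_j^(ℓ_j), where ℓ_j is an 𝔽₂-cocycle on ∂W supported on j-edges.

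**Step 3: closing up in a finite cover.** Apply (F2) to W and all hyperplanes meeting W, and put Y₁ = Γ₁\Y. Define j-edges in Y₁ using the images of the members of ℋ_j. Inside W these are the same edges as before. No square of Y₁ has both a j-edge and a j′-edge with j ≠ j′. No cube meeting the image of Θ has a j-edge.

Let Y₁⁻ be the union of the cubes disjoint from Z′. Then Y₁ = Y₁⁻ ∪ W, with intersection ∂W. Let B_j be the union of the cubes having no j-edge. The Mayer–Vietoris sequence relative to B_j sends ℓ_j to a class in H²(Y₁,B_j;𝔽₂).

This class dies in a finite cover. To see this, use the exact sequence

H¹(B_j) → H²(Y₁,B_j) → H²(Y₁).

First kill its image in H²(Y₁) by (F3). It then comes from a class on the preimage of B_j. The components of that preimage are locally convex, so their fundamental groups are quasiconvex. By (F1), that class dies in a further cover.

Let Y₂ = Γ₂\Y be a finite cover that kills all these classes. Since B_j contains every vertex, there are no relative 0-cochains. So on each copy of ∂W we have

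ℓ_j = a_j + b_j.

Here a_j is a cocycle on the preimage Y₂⁻ of Y₁⁻, and b_j is a cocycle on the copies of W. Both are supported on j-edges. The product a = ∏ ι_j^(a_j) is a Q-valued cocycle on Y₂⁻, because no square involves two indices.

On each copy of W, write b_j as the coboundary of a function g_j that vanishes on Z′. Then g_j(w) ≠ 0 only if S(w) meets ℋ_j. So each cube of ∂W involves at most one index, and ∏ ι_j^(g_j) is a gauge transformation from ℓ to a. It is trivial on cubes that meet Θ.

Glue the bundle defined by a to the copies of 𝓛 over W∖Z. The result has a section over the image of H, and likewise over the image of H′. Indeed, a is trivial along these images and f is constant on Θ, and the two resulting sections agree on ∂W.

Let G₂ be the preimage of Γ₂ in G, so that G₂ ∩ P′ = N_{P′} for all P′. Pull the bundle back to X. By the local description in Step 1, it extends G₂-equivariantly across the omitted sets X_{P′}.

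Since X is simply connected, the extended bundle is trivial, and the action on it defines r: G₂ → Q. The local description gives the stated restrictions to parabolic subgroups. The sections show that r kills the stabilisers of H and H′. ∎

### Embedding in a graph product

**Proposition 5.2.** *Let G act relatively geometrically on X. Suppose that for every pair H, H′ at every P, some finite-index subgroup G₂ has a homomorphism to a group in 𝒰 that is injective on G₂ ∩ P and trivial on the stabilisers of H and H′. Then G ∈ 𝒰.*

*Proof.* Let r be such a homomorphism. The elements g ∈ G₂ for which gH′ crosses H form finitely many double cosets of the two stabilisers. So r takes finitely many values on them.

Groups in 𝒰 are residually finite. Using this and (F2), choose a normal finite-index subgroup G₃ such that:

- G₃ lies in each G₂, for a set of orbit representatives of pairs;
- hyperplanes in one G₃-orbit never cross;
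- r(g) = 1 whenever g ∈ G₃ and gH′ crosses H.

By conjugating, we get a homomorphism rᵢ: G₃ → Qᵢ for each G₃-orbit of pairs (Hᵢ,Hᵢ′). Call the hyperplanes in G₃Hᵢ ∪ G₃Hᵢ′ *i-marked*, and put

λᵢ(gHᵢ) = λᵢ(gHᵢ′) = rᵢ(g).

This is well defined and equivariant. It takes equal values on crossing i-marked hyperplanes.

Say that two hyperplanes *osculate* if they are disjoint and their carriers meet. Take a deep filling with K ≤ G₃. By (F2) there is a finite-index subgroup G₄ with K ≤ G₄ ≤ G₃ such that osculating hyperplanes of Y have distinct, non-crossing images in G₄\X.

Suppose H and H″ osculate at a vertex of X. Then one of the following holds.

- **(a)** Their G₄-orbits are distinct and contain no crossing representatives.
- **(b)** For some i, both are i-marked and λᵢ(H) ≠ λᵢ(H″).

Indeed, if their images in Y osculate, then (a) holds. Otherwise the two dual edges at that vertex become equal or span a square in Y. Lifting back gives H″ = kH′, where H, H′ is a pair at some P and 1 ≠ k ∈ N_P. Injectivity on the parabolic subgroup gives (b).

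Let 𝒢 be the graph product of the Qᵢ and of one copy of ℤ/2 for each G₄-orbit of hyperplanes. The commutation rules are:

- two hyperplane generators commute if their orbits have crossing representatives;
- the Qᵢ commute with one another;
- Qᵢ commutes with the generators of the orbits that are not i-marked.

Fix a vertex o. For g ∈ G₄, take an edge path from o to go and write down the generators of the hyperplanes it crosses. For each i, insert the syllable λᵢ(H⁻)⁻¹λᵢ(H) just before each i-marked hyperplane H, where H⁻ is the previous i-marked one. At the end insert λᵢ(H⁻)⁻¹rᵢ(g). If there is no previous i-marked hyperplane, read λᵢ(H⁻) as 1.

The resulting element of 𝒢 is unchanged by removing a backtrack or moving the path across a square. By equivariance we obtain a homomorphism G₄ → 𝒢.

Suppose go ≠ o, and use a geodesic path. A word that represents 1 in a graph product reduces to the empty word by swapping commuting syllables, merging adjacent syllables from one factor, and deleting trivial syllables [Gr]. Suppose our word does so, and consider the first cancellation of two hyperplane letters.

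Their hyperplanes are distinct and lie in one orbit, so they are disjoint. Join them by a maximal chain of pairwise disjoint separating hyperplanes. The geodesic crosses this chain in order, and consecutive members osculate.

Consecutive letters of kind (a) can neither swap nor cancel. For consecutive letters of kind (b), the Qᵢ-syllables between them have nontrivial product. These syllables cannot pass either letter, so the two letters never become adjacent. Hence the ends of the chain cannot cancel, a contradiction.

So the kernel of G₄ → 𝒢 fixes o. It is normal in G₄, and maximal parabolic subgroups are malnormal and of infinite index, so it is trivial. Corollary 3.3 completes the proof. ∎

**Proposition 5.3.** *Groups of type II or III are flexible.*

*Proof.* Fix S and independent elements tᵢ. Conjugate the parabolic ones into fixed peripheral subgroups.

Let P be a peripheral subgroup other than a free cusp group. Choose a basis a₁,…,a_b of Hom(P,ℚ) whose members are nonzero on every tᵢ ∈ P. This is possible because χ(tᵢ) ≠ 0. After rescaling the basis, choose dual elements x₁,…,x_b ∈ P. On the finite-index subgroup ⟨x₁,…,x_b⟩[P,P], define

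σ(p) = (p, x₁^(−a₁(p)), …, x_b^(−a_b(p))) ∈ Q = Pᵇ⁺¹ ⋊ Sym(b+1).

This is an injective homomorphism, and Q ∈ 𝒰.

A tuple with entries x and x⁻¹ in two places, and 1 elsewhere, is a product of two involutions. Such tuples generate all tuples whose product lies in [P,P], because

(x,x⁻¹)(y,y⁻¹)((yx)⁻¹,yx) = (xyx⁻¹y⁻¹,1).

So Proposition 5.1 applies to σ.

For a free cusp group ℤ², apply case 2 of that proposition to the two coordinate maps into ℤ ≤ D_∞, and take their product. Proposition 5.2 now gives G ∈ 𝒰.

We prescribe the counts in three stages. Each stage leaves the earlier coordinates unchanged.

*Peripheral subgroups other than free cusps.* An SL₂-system θ on P gives one on Q, with underlying set Ω × {0,…,b}. Pull it back by the map r of Proposition 5.1, and induce to G. The result is S-admissible provided θ is admissible for a suitable finite subset of P, depending only on r and S.

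Its counts vanish on the other peripheral subgroups of this kind. On tᵢ ∈ P they equal

m (a_θ(tᵢ) + Σ_j a_θ(x_j)),

with m > 0 independent of i. Taking θ = U^χ raises the counts on P by a positive constant. Since each P has free counts, 𝒞 maps onto these coordinates.

*Free cusps.* For a free cusp group A, choose ℓ: A → ℤ so that the numbers mᵢ = ℓ(tᵢ)/χ(tᵢ), for tᵢ ∈ A, are distinct and nonzero. Apply case 2 of Proposition 5.1 to

σ = ℓ·(w₁,w₂,w₃): A → ℚ³ ⋊ Sym(3).

Lemma 2.1 lets us change each of these coordinates in either direction, without changing any other parabolic coordinate.

*Loxodromic elements.* Add the maximal cyclic subgroups containing the loxodromic tᵢ to the peripheral structure. Fill only the original peripheral subgroups. For a deep filling, the added subgroups form an almost malnormal quasiconvex family in Γ [Os].

Fix one loxodromic tᵢ. By Wise's malnormal special quotient theorem [W1], killing sufficiently deep finite-index subgroups of the other members gives a hyperbolic virtually special quotient. The element tᵢ still has infinite order in it [Os].

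Its cyclic subgroup is a virtual retract [HW]. This gives a ℚ-system on G with a nonzero slope for tᵢ and zero slopes for all other listed elements. By Lemma 2.1, ±**e**ᵢ ∈ 𝒞. Hence 𝒞 = ℚᵏ. ∎

## 6. Proof of Theorem 1.1

We show that every fibred group G = F ⋊_φ ℤ is flexible, by induction on the rank of F. We may replace φ by a power.

If F is trivial, then G = ℤ, which is flexible. If F = ℤ, then G = ℤ², which is of type I.

Suppose the rank is at least 2. Choose a maximal proper φ-periodic free factor system, F = B₁ ∗ … ∗ B_k ∗ F_r, and pass to a power of φ that preserves each conjugacy class [Bᵢ]. Then φ is fully irreducible relative to this system [DKM, §§2–3]. The suspensions Bᵢ ⋊ ℤ are flexible by induction. There are three cases.

**Sporadic case: F = B₁ ∗ B₂ or F = B₁ ∗ ℤ.** After a further power, G is an amalgam or HNN extension of the suspensions over a subgroup ⟨t⟩, where χ(t) generates χ(G) [DKM, §4]. So G is of type I.

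**Non-sporadic, with every periodic conjugacy class carried by the Bᵢ.** Here k+r ≥ 3, since the commutator class in F₂ is periodic. Then G is hyperbolic relative to the suspensions and acts relatively geometrically on a CAT(0) cube complex ([DK, Theorem 1.1], in the form given in [DKM, §3]).

Represent φ on a graph that has disjoint invariant subgraphs carrying the Bᵢ. Its mapping torus is an aspherical 2-complex containing classifying spaces for the suspensions. So G is of type II.

**Non-sporadic, with some other periodic conjugacy class.** Then φ is geometric ([BH] for k = 0; [HM, Part I, §2] and [GH] in general). This means that F has a φ-invariant splitting with vertex groups Bᵢ and π₁Σ, where Σ is a compact surface. There is one edge for each boundary component of Σ but one, and φ acts on Σ as a pseudo-Anosov map.

After a power, the suspension of this splitting has vertex groups Bᵢ ⋊ ℤ and π₁M. By Thurston's theorem M is a finite-volume hyperbolic 3-manifold, and it has a free cusp.

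A finite-index subgroup of π₁M acts relatively geometrically on a CAT(0) cube complex [EG, §3]. Since cusp subgroups and their finite-index subgroups are separable, we can arrange that each cusp group A fixes X_A pointwise. By M. Hall's theorem for π₁Σ ≤ F, every finite-index subgroup of π₁M contains the intersection of π₁M with a normal finite-index subgroup of G. So G is virtually of type III.

Propositions 4.2 and 5.3 show that G is flexible in all three cases. Every Fₙ ⋊ ℤ is virtually fibred, so it lies in 𝒰. This is Theorem 1.1. ∎
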